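\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{claim}[theo]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theo]{Definition}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\E}{\mathbb E}
\newcommand{\gw}{\operatorname{gw}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Additive Approximation for Edge-Modification Problems:\\ the Hereditary Case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a graph property $\cP$, let $E'_\cP(G)$ be the least number of edge additions and deletions after which $G$ satisfies $\cP$. Alon, Shapira and Sudakov determined the monotone properties for which $E'_\cP$ can be efficiently approximated within an additive error of $n^{2-\delta}$, and asked for an analogue for hereditary properties. We give a complete answer.
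\begin{enumerate}
\item[(1)] If $\cP$ is essentially the property of being empty, complete, empty or complete, or split, then such an approximation can be found in polynomial time for some $\delta>0$.
\item[(2)] For every other nontrivial hereditary property and every $\delta>0$, finding one is $NP$-hard.
\end{enumerate}
The exceptions in (1) are described by four explicit families of excluded graphs. The reductions in (2) are deterministic, and combine Ramsey theory and Paley graphs with an inequality for Gaussian widths.
\end{abstract}

\section{Introduction}

\subsection{Definitions, background and motivation}

A graph property is \emph{hereditary} if it is preserved by deleting vertices, and \emph{monotone} if it is also preserved by deleting edges. Throughout, $\cP$ is a hereditary property that holds for arbitrarily large graphs and fails for some graph. We write $E'_\cP(G)$ for the least number of pairs of vertices of $G$ that must be \emph{edited}, that is, added or deleted, to obtain a graph satisfying $\cP$.

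Alon, Shapira and Sudakov \cite{ASS} showed that for monotone $\cP$ one can approximate $E'_\cP$ within $\epsilon n^2$ in polynomial time, and noted that this extends to hereditary properties. Their main hardness theorem is a dichotomy for monotone properties. If some bipartite graph violates $\cP$, then an error of $n^{2-\delta}$ is achievable for some $\delta>0$. Otherwise this is $NP$-hard for every $\delta>0$. They left open whether there is such a theorem for hereditary properties.

The answer must have a different form. A graph is \emph{split} if its vertex set is the union of a clique and an independent set. There are $2^{\Omega(n^2)}$ split graphs on $n$ vertices, yet the distance to being split can be computed exactly from the degree sequence \cite{HS}. We show that this is the only new exception, apart from trivial ones.

\subsection{The dichotomy}

Let $2K_t$ be the complement of $K_{t,t}$. Let $Q_t$ consist of a $t$-clique and $t$ isolated vertices, and let $\overline{Q}_t$ be its complement.

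\begin{definition}
$\cP$ is \emph{degenerate} if for some $t$ both of the following hold.
\begin{itemize}
\item Neither $K_{t,t}$ nor $2K_t$ satisfies $\cP$.
\item Either all split graphs satisfy $\cP$, or neither $Q_t$ nor $\overline Q_t$ does.
\end{itemize}
\end{definition}

\begin{theo}\label{main}
Let $\cP$ be a hereditary property.
\begin{enumerate}
\item If $\cP$ is degenerate, then for some $\delta>0$ one can approximate $E'_\cP$ on $n$-vertex graphs within an additive error of $n^{2-\delta}$ in polynomial time.
\item Otherwise, for every fixed $\delta>0$ it is $NP$-hard to approximate $E'_\cP$ within an additive error of $n^{2-\delta}$.
\end{enumerate}
\end{theo}

A monotone property is degenerate exactly when some bipartite graph violates it, so Theorem \ref{main} contains the dichotomy of \cite{ASS}. The property may have infinitely many minimal forbidden induced subgraphs, and need not be decidable. No graph on three or more vertices is an induced subgraph of both $K_{t,t}$ and $2K_t$, which gives the first assertion below. The others are immediate.

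\begin{coro}\label{cor}
For every $\delta>0$ and every graph $H$ with at least three vertices, it is $NP$-hard to approximate the distance to being induced $H$-free within $n^{2-\delta}$. The same holds for being perfect, chordal, an interval graph or a threshold graph.
\end{coro}

\subsection{Related work}

\subsubsection{Hardness of edge-modification problems}
Yannakakis \cite{Y} asked for hardness results covering whole families of properties. Many individual hereditary properties are treated in \cite{NSS}. The closest work to ours is that of Alon and Stav \cite{ASt}, who proved hardness with error $n^{2-\delta}$ for several subfamilies of hereditary properties, and raised a conjecture on induced $H$-freeness. Aravind, Sandeep and Sivadasan \cite{ArSS} proved that the \emph{exact} distance to induced $H$-freeness is $NP$-hard whenever $H$ has at least three vertices. As far as we know, even the hardness of exact computation was not known in the generality of Theorem \ref{main}.

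Recent extensions of \cite{ASS} concern forbidden subgraphs that need not be induced. Gishboliner and Honest \cite{GH} completed the classification of the exact $H$-free deletion problem. Generalized Tur\'an versions are treated in \cite{CHLMX,GLS}.

\subsubsection{Sources of the methods}
Placing a blown-up instance in a pseudo-random graph is an idea of Alon \cite{Al}, also used in \cite{ASS}. Our types are the colored graphs of Bollob\'as and Thomason \cite{BT} and of Alon and Stav \cite{ASt2}. The use of shattering to control hereditary properties follows Alon, Balogh, Bollob\'as and Morris \cite{ABBM}. Encoding Label Cover by a linear subspace is due to Guruswami, Raghavendra, Saket and Wu \cite{GRSW}, and our version builds on that of Bri\"et, Regev and Saket \cite{BRS}.

\subsection{Organization}
Section \ref{tools} collects the basic tools. Section \ref{overview} describes the reduction and states the three results on which it rests. They are proved in Sections \ref{Smatrix}, \ref{Sanchor} and \ref{Sframes}, and Section \ref{Smain} deduces Theorem \ref{main}. Section \ref{open} contains some remarks.

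\section{Types, Dimension and Paley Graphs}\label{tools}

We give edges the sign $+1$ and non-edges the sign $-1$. The \emph{sign matrix} of a graph has these entries, with $+1$ on the diagonal.

\begin{definition}[Types]
A \emph{type} is a finite set with a symmetric function $\tau$ from pairs of its elements to $\{1,-1,0\}$, such that $\tau(u,u)\ne0$. We call these values \emph{black}, \emph{white} and \emph{gray}, and call $\tau(u,u)$ the color of $u$. A graph \emph{conforms} to $\tau$ via a map $\varphi$ from its vertices to $\tau$ if each pair $vv'$ has sign $\tau(\varphi(v),\varphi(v'))$ whenever this value is nonzero. A type is \emph{admissible} if every graph conforming to it satisfies $\cP$.
\end{definition}

Admissibility is preserved by deleting a vertex and by recoloring a gray pair. It is also preserved by adding a \emph{twin} of $u$, that is, a vertex $u'$ of the same color with $\tau(u',v)=\tau(u,v)$ for all old vertices $v$, including $u$. A pair $z,z'$ is \emph{mixed} if $\tau(z,z),\tau(z,z'),\tau(z',z')$ are not all equal.

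A \emph{partial type} $\sigma$ may also have unspecified entries, denoted $*$, including on the diagonal. It is \emph{feasible} if these can be replaced by signs so as to give an admissible type. A \emph{pattern} for $\sigma$ consists of disjoint finite classes $V_u$, $u\in\sigma$, and a sign for each pair of distinct vertices $v\in V_u$, $v'\in V_{u'}$ with $\sigma(u,u')\neq*$. This sign must be $\sigma(u,u')$ unless that entry is gray. A pattern \emph{occurs} in a graph if some injection into the graph preserves all its signs.

\begin{lemma}\label{witness}
Every infeasible partial type $\sigma$ has a pattern that occurs in no graph satisfying $\cP$.
\end{lemma}

\begin{proof}
We use partite amalgamation, as in \cite{NR}. For each way $\tau$ of replacing the $*$'s by signs, choose a graph $F_\tau$ that conforms to $\tau$ and violates $\cP$. Each $F_\tau$ defines a pattern for $\sigma$. Let $B$ be a pattern containing all of them.

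Suppose $\sigma(u,u')=*$. Form a pattern $B'$ as follows. Take $V_u$ and $V_{u'}$ very large. For every choice of subsets of them of the sizes they have in $B$, add fresh vertices to the other classes so as to complete a copy of $B$. Give the remaining gray pairs arbitrary signs. By Ramsey's theorem (its bipartite form if $u\neq u'$), for every assignment of signs to the pairs between $V_u$ and $V_{u'}$, some copy of $B$ has all these pairs of one sign.

Apply this operation once for each $*$, each time to the pattern last obtained. If the final pattern occurs in a graph, then that graph contains a copy of $B$ in which each $*$ has become a single sign. These signs define some $\tau$, and the graph has $F_\tau$ as an induced subgraph.
\end{proof}

For each infeasible partial type we fix one such pattern, called its \emph{witness}.

For a finite set $\Omega$, the space $L^2(\Omega)$ is taken with the uniform probability measure. Columns of a matrix are viewed as vectors in $L^2$ of its row set. The (Vapnik--Chervonenkis) \emph{dimension} of a $\pm1$ matrix is the largest number of rows on which its columns exhibit all sign vectors. We use three standard facts.
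\begin{enumerate}
\item[(V1)] A matrix with $m$ rows and dimension at most $d$ has at most $\sum_{i\le d}\binom mi$ distinct columns (the Sauer--Shelah lemma). Hence a matrix made of boundedly many blocks of bounded dimension has bounded dimension.
\item[(V2)] For $0<r\le2$, the columns of a matrix of dimension at most $d$ can be partitioned into at most $C_dr^{-2d}$ classes of diameter at most $r$ (Haussler \cite{Ha}).
\item[(V3)] A matrix of sufficiently large dimension contains any fixed $\pm1$ matrix. If its rows and columns are vertices of a graph, the copy can be found on disjoint sets of vertices.
\end{enumerate}

\begin{lemma}\label{disc}
Let $B$ be a matrix with $O(n)$ rows and columns and with entries in $[-2,2]$, all of whose submatrices have sum $O(n^{1.6})$ in absolute value. If $M$ is a $\pm1$ matrix of the same shape and of dimension at most $d$, where $d\ge1$, then $|\sum B_{uv}M_{uv}|=O(n^{2-1/(5d)})$.
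\end{lemma}

\begin{proof}
Apply (V2) with $r=n^{-1/(10d)}$ and replace each column of $M$ by a fixed member of its class. This changes the sum by $O(r^2n^2)$. The new matrix consists of $O(n^{0.2})$ constant submatrices, so the new sum is $O(n^{1.8})$.
\end{proof}

Let $p\equiv1\pmod4$ be a prime and $\chi$ the quadratic character of $\mathbb F_p$. We need two properties of the Paley graph. The first is its eigenvalue bound. The second follows from Weil's bound by completing sums (see \cite{IK}).
\begin{enumerate}
\item[(P1)] If $|f|,|g|\le1$, then $|\sum_{u,v}f(u)g(v)\chi(u-v)|\le p^{3/2}$.
\item[(P2)] For fixed $k$, any distinct $v_1,\dots,v_k$ and any interval $I$ of length $\Omega(p)$, each sign vector equals $(\chi(y-v_i))_{i\le k}$ for a $2^{-k}+o(1)$ fraction of the $y\in I$.
\end{enumerate}

\section{Overview of the Proof of Theorem \ref{main}}\label{overview}

We put the hard instance on a small set $X$, and attach $X$ to a few much larger sets, called \emph{anchors}. Since editing the anchors is expensive, they restrict what an optimal solution can do inside $X$. The following definition describes how the anchors are arranged.

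\begin{definition}[Frames]
A \emph{frame} consists of an admissible type $\Gamma$, possibly empty, weights $a_u\in\{1,2\}$ for $u\in\Gamma$, and two functions $h_1,h_2:\Gamma\to\{1,-1,0\}$. An \emph{extension} is a type containing $\Gamma$, and its other vertices are \emph{new}.

A \emph{kind} is a pair $(\rho,D)$ with \emph{sort} $\rho\in\{1,2\}$ and $D\subseteq\Gamma$. A new vertex $z$ of an extension $\tau$ has this kind if $\tau(z,u)=h_\rho(u)$ for all $u\in D$. A kind is \emph{feasible} if it appears in an admissible extension. Put $c_\rho(u)=1/2$ if $h_\rho(u)=0$, and $c_\rho(u)=1$ otherwise. The \emph{price} of $(\rho,D)$ is $\sum_{u\notin D}a_uc_\rho(u)$. Let $m_\rho$ be the least price of a feasible kind of sort $\rho$. The feasible kinds attaining it are \emph{optimal}.
\end{definition}

A \emph{clone} of $u\in\Gamma$ is a new vertex $u'$, of either color, with $\tau(u',v)=\Gamma(u,v)$ for all $v\in\Gamma$. A $2\times2$ matrix is \emph{non-additive} if $M_{11}+M_{22}\ne M_{12}+M_{21}$. We call a frame
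\begin{itemize}
\item \emph{rigid} if for every optimal $(\rho,D)$ and every $u\notin D$ we have $h_\rho(u)=0$, and no admissible extension has a gray pair joining a vertex of kind $(\rho,D)$ to a clone of $u$;
\item \emph{tight} if no admissible extension has a gray pair joining two new vertices of optimal kinds;
\item \emph{rich} if some admissible extension $\tau$ has new vertices $z_1,z_2$ of optimal kinds of sort 1, and $z_1',z_2'$ of optimal kinds of sort 2, with $(\tau(z_i,z'_j))$ non-additive.
\end{itemize}
If $h_1=h_2$, we write a kind simply as $D$. In that case a tight frame is rich as soon as an admissible extension has a mixed pair of new vertices of optimal kinds: use these two vertices and their twins.

Replacing all graphs by their complements affects neither degeneracy nor the complexity of the problem.

\begin{lemma}\label{frames}
If $\cP$ is not degenerate, then, possibly after complementing, one of the following holds.
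\begin{enumerate}
\item[(a)] There is a rigid, tight and rich frame.
\item[(b)] There is a rigid frame with $h_1=h_2$ and exactly two optimal kinds $D_1,D_2$. Some admissible extension has white vertices of these two kinds joined in gray. No admissible extension has two new vertices of the same optimal kind joined in black.
\end{enumerate}
\end{lemma}

Given a frame, an integer $n$, and a graph on $X=X_1\cup X_2$ with $x=|X|=o(n)$, we define the \emph{host graph} $G$. Choose a prime $p\equiv1\pmod 4$ with $p=\Theta(n)$, large enough to hold disjoint intervals $A_u\subset\mathbb F_p$ of lengths $a_un$ and, outside them, the set $X$. The vertices of $G$ are $X$ and the anchors $A_u$. Pairs between $A_u$ and $A_v$, including the case $u=v$, get the sign $\Gamma(u,v)$. Pairs between $X_\rho$ and $A_u$ get the sign $h_\rho(u)$. Wherever this prescribes $0$ for a pair $yy'$, we use $\chi(y-y')$ instead. Put
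\[
K=(m_1|X_1|+m_2|X_2|)\,n .
\]
A \emph{standard extension} is a partial type obtained by adding to $\Gamma$ new vertices of prescribed optimal kinds, where a vertex of kind $(\rho,D)$ has the entry $*$ on all of $\Gamma\setminus D$.

\begin{lemma}[The Anchor Lemma]\label{anchor}
For every rigid frame there is $c>0$ such that the following hold for each fixed $s$, as $n\to\infty$.
\begin{enumerate}
\item[(i)] Let $\tau$ be a fixed admissible extension, and let $\varphi$ map each $X_\rho$ to new vertices of optimal kinds of sort $\rho$. If $e$ edits make $G[X]$ conform to $\tau$ via $\varphi$, then $E'_\cP(G)\le K+e+O(n^{2-c})$.
\item[(ii)] Suppose $G'$ satisfies $\cP$ and is obtained from $G$ by at most $K+x^2$ edits. Then at least $K-O(n^{2-c})$ of the edited pairs are not inside $X$. Moreover, there is $Z\subseteq X$ with $|Z|=O(x^2/n+n^{1-c})$ such that the vertices of each $X_\rho\setminus Z$ can be assigned optimal kinds of sort $\rho$, with the following property. For every infeasible standard extension with at most $s$ new vertices, the part of its witness on the new vertices does not occur in $G'[X\setminus Z]$ with each class placed on vertices of its prescribed kind.
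\end{enumerate}
\end{lemma}

In case (b) this leads directly to a reduction from MAX-CUT. In case (a) it forces the solution inside $X$ to have bounded dimension. The cost of editing a pseudo-random graph into such a graph is nearly a linear function of the result. We are thus left with optimizing a linear function over a family of matrices about which almost nothing is known. Our main technical result is that this is always hard.

Let $W$ be a real matrix on $\Omega\times Y$. For a matrix $M$ on $(\Omega\times[b])\times(Y\times[b'])$, let $\val(M)$ be the average of $W(\omega,y)M((\omega,i),(y,j))$. A \emph{random $s\times s$ submatrix} has its rows and columns chosen uniformly and independently.

\begin{theo}\label{matrix}
Let $d\ge1$. Let $\cM$ be a family of $\pm1$ matrices that is closed under deleting, permuting and repeating rows and columns, and contains a non-additive $2\times2$ matrix. Then there are $M_0\in\cM$, an integer $s$ and rationals $\nu,\eta,\theta>0$ for which the following problem is $NP$-hard. Given a rational matrix $W$ on $\Omega\times Y$ with entries in $[-|\Omega|,|\Omega|]$, distinguish between:
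\begin{itemize}
\item[] {\rm YES:} Some matrix $M$ on $\Omega\times Y$, obtained by selecting rows and columns of $M_0$ with repetition, has $\val(M)\ge\theta+\eta$.
\item[] {\rm NO:} For all $b,b'$, we have $\val(M)\le\theta-\eta$ for every $\pm1$ matrix $M$ of dimension at most $d$ whose random $s\times s$ submatrix lies outside $\cM$ with probability at most $\nu$.
\end{itemize}
\end{theo}

The proof takes $M_0$ to nearly maximize the Gaussian width of its centered columns. The columns of $W$ imitate a Gaussian vector in a subspace $H$. In a YES instance, $H$ contains a copy of the centered columns of $M_0$. In a NO instance, projecting onto $H$ reduces by a constant the width of every competitor that is wide enough to matter.

\section{Proof of Theorem \ref{matrix}}\label{Smatrix}

For a finite set $S$ in a Euclidean space, let $\gw(S)=\E\max_{v\in S}\ip gv$, where $g$ is a standard Gaussian vector. This is a continuous function of the Gram matrix of $S$. Call $S$ \emph{thin} if it has diameter at most 2 and admits the partitions in (V2). Subsets and orthogonal projections of thin sets are thin. A \emph{$k$-wise independent vector} is a random vector whose coordinates in some orthonormal basis are $k$-wise independent uniform signs.

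The first two lemmas are standard. The first is a form of Dudley's chaining bound.

\begin{lemma}\label{chain}
There is $C=C(d)$ with the following property. Let $S$ be thin, and let $\xi$ be standard Gaussian or $8d$-wise independent. For $0<r\le 2$ put
\[
I_r=\max\{\ip\xi{v-v'}:v,v'\in S,\ \|v-v'\|\le r\}.
\]
Then $(\E I_r^2)^{1/2}\le C\sqrt r$. In particular, $\gw(S)\le2C$.
\end{lemma}

\begin{proof}
In both cases $\ip\xi v$ has $L^{8d}$ norm at most $\sqrt{8d}\,\|v\|$. Put $r_j=2^{-j}r$, and let $f_j(v)$ be a representative of the class of $v$ in the partition of diameter $r_j$. Write $v-v'$ as a sum of $f_0(v)-f_0(v')$ and the increments $\pm(f_{j+1}-f_j)$ at $v$ and $v'$. A term at level $j$ has norm at most $3r_j$ and takes $O(r_j^{-4d})$ values. So the largest inner product of $\xi$ with such a term has $L^{8d}$ norm $O(r_j^{-1/2}\cdot r_j)$. Now sum over $j$.
\end{proof}

\begin{lemma}\label{moments}
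For all $L$ and $\epsilon>0$ there is $k$ with the following property. Let $\xi$ be $k$-wise independent, and let $S$ consist of at most $L$ vectors of norm at most 1, whose coordinates are at most $1/k$ in absolute value. Then $|\E\max_{v\in S}\ip\xi v-\gw(S)|\le\epsilon$.
\end{lemma}

\begin{proof}
Otherwise take counterexamples with $k\to\infty$ whose Gram matrices converge. Each fixed joint moment of the variables $\ip\xi v$ is eventually the same as for independent signs, and hence converges to the Gaussian moment. So the joint distributions converge to the Gaussian one. Since second moments are bounded, the expected maxima converge too, a contradiction.
\end{proof}

The next inequality measures the width that is lost under a projection.

\begin{lemma}\label{gain}
Let $\Pi$ be an orthogonal projection and $Q=I-\Pi$. Let $v(g)\in S$ maximize $\ip g{\Pi v}$, with a fixed rule for ties. Put $\Delta=\E\|Q(v(g)-v(g'))\|$, where $g,g'$ are independent standard Gaussians. Then for every integer $\ell\ge1$,
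\[
\gw(S)\ge\gw(\Pi S)+\frac{\Delta}{3\ell}-\frac{\gw(\Pi S)}{\ell^2}.
\]
\end{lemma}

\begin{proof}
Let $\phi=\pi/(2\ell)$ and $v_i=v(g\cos i\phi+g'\sin i\phi)$. The pairs $(v_i,v_{i+1})$ are identically distributed, $v_0=v(g)$ and $v_\ell=v(g')$. By the triangle inequality, $\E\|Q(v_0-v_1)\|\ge\Delta/\ell$. Also $\E\ip g{\Pi v_1}=\gw(\Pi S)\cos\phi$, because $g$ is $\cos\phi$ times the Gaussian defining $v_1$, plus an independent centered vector.

Take a third independent Gaussian $g''$, so that $\Pi g+Qg''$ is standard Gaussian. Let $v$ be whichever of $v_0,v_1$ has the larger value of $\ip{g''}{Qv}$, breaking ties by a fair coin. Given $g$ and $g'$, each is chosen with probability $1/2$. Hence
\[
\gw(S)\ge\E\ip{\Pi g+Qg''}v=\frac{1+\cos\phi}2\gw(\Pi S)+\frac{\E\|Q(v_0-v_1)\|}{\sqrt{2\pi}} .
\]
The lemma follows since $(1-\cos\phi)/2\le\ell^{-2}$.
\end{proof}

Our source of hardness is Smooth Label Cover. An instance is a regular graph on a set $V$, with a map $\pi_{ev}:[R]\to[R']$ for each edge $e$ and each endpoint $v$ of $e$. A labeling $V\to[R]$ \emph{satisfies} $e=vv'$ if $\pi_{ev}$ and $\pi_{ev'}$ send the labels of $v$ and $v'$ to the same element. We use the following result from \cite{GRSW}, based on \cite{Kh}; see the formulation in \cite[Section 2]{BRS}.

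\begin{theo}\label{slc}
For every $\zeta>0$ there are $R,R'$ such that it is $NP$-hard to distinguish instances in which some labeling satisfies all edges from those in which every labeling satisfies less than a $\zeta$ fraction. This holds even if, for every $v$ and $i\ne j$, we have $\pi_{ev}(i)=\pi_{ev}(j)$ for at most half of the edges $e$ at $v$.
\end{theo}

In the next lemma it is essential that $\eta_0$ does not depend on $q$.

\begin{lemma}\label{subspace}
For every $0<\alpha<1$ there is $\eta_0>0$ such that for every $q\geq2$ the following is $NP$-hard. Given a set $\Omega_0$ and a rational subspace $H\subset L^2(\Omega_0)$ of functions of mean zero, distinguish between:
\begin{itemize}
\item[] {\rm YES:} There is $\kappa:\Omega_0\to[q]$ with equal fibers such that $f\circ\kappa\in H$ for every $f\in L^2([q])$ of mean zero.
\item[] {\rm NO:} For every $b$ and every $u:\Omega_0\times[b]\to\{0,\pm2\}$ with $\|\Pi u\|\ge\alpha$, we have $\|u-\E u-\Pi u\|\ge\eta_0$.
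\end{itemize}
Here $\Pi$ is the orthogonal projection onto $H$, whose members are viewed as functions on $\Omega_0\times[b]$.
\end{lemma}

\begin{proof}
Apply Theorem \ref{slc} with $\zeta=\alpha^2/256$. Put $\lambda=\alpha/(4R^{3/2})$, and let $\eta_0$ be sufficiently small in terms of $\alpha$ and $R$. Let $\Omega_0=V\times[q]^R$. Let $H$ consist of the functions $h(v,y)=\sum_jf_{v,j}(y_j)$, where the $f_{v,j}\in L^2([q])$ have mean zero and satisfy
\begin{equation}\label{cons}
\sum_{j\in\pi_{ev}^{-1}(i)}f_{v,j}=\sum_{j\in\pi_{ev'}^{-1}(i)}f_{v',j}\qquad\text{for all edges }e=vv'\text{ and all }i\in[R'].
\end{equation}
If a labeling $v\mapsto j(v)$ satisfies all edges, take $\kappa(v,y)=y_{j(v)}$.

Conversely, suppose that $h=\Pi u$ has $\|h\|\ge\alpha$ and $\|u-\E u-h\|<\eta_0$. We find a labeling satisfying a $\zeta$ fraction of the edges. Let $u_v,h_v$ be the restrictions to a vertex $v$, and put $e_v=\|u_v-\E u-h_v\|$. Call $v$ \emph{clean} if $e_v^2\le\eta_0$. All but an $\eta_0$ fraction of the vertices are clean. Let $L_v=\{j:\|f_{v,j}\|\ge\lambda\}$.

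We claim that $|L_v|\le2$ for clean $v$. (This is a simple relative of the theorem of \cite{FKN}.) Choose independent uniform $y,y'\in[q]^R$ and one uniform element of $[b]$. For $j\in L_v$ put $\Delta_j=f_{v,j}(y'_j)-f_{v,j}(y_j)$, and let $U_j$ be the change in $u_v$ when $y_j$ is replaced by $y_j'$. In $L^2$ we have $\|\Delta_j\|\ge\sqrt2\lambda$ and $\|U_j-\Delta_j\|\le2e_v$, so $\|U_j\|\ge\lambda$. As $U_j\in\{0,\pm2,\pm4\}$, we get $|U_j|\ge2$ with probability at least $\lambda^2/16$. Thus $|\Delta_j|\ge1$ with probability at least $\lambda^2/16-4e_v^2\ge\lambda^2/32$.

If $L_v$ has three elements, the three independent events $|\Delta_j|\ge1$ all hold with probability at least $(\lambda^2/32)^3$. Consider the eight points obtained by taking $y_j$ or $y_j'$ in these three coordinates. When the events hold, four of the points have values of $h_v$ that are pairwise at least 1 apart. Two of the four have the same value of $u_v$. Hence $|u_v-\E u-h_v|\ge1/2$ at one of the eight points. This has probability at most $32e_v^2\le32\eta_0$, a contradiction that proves the claim.

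Since $h_v$ has mean zero, $\|h_v\|\le2+e_v$. Therefore the fraction $\mu$ of vertices with $\|h_v\|\ge\alpha/2$ satisfies $\alpha^2\le\alpha^2/4+8\mu+2\eta_0^2$, and so $\mu\ge\alpha^2/16$. Choose a random vertex $v$ and a random edge $e=vv'$ at $v$. With probability at least $(\mu-\eta_0)/2-\eta_0\ge\alpha^2/64$, both ends are clean, $\|h_v\|\ge\alpha/2$, and $\pi_{ev}$ is injective on $L_v$.

In this event some $j$ has $\|f_{v,j}\|\ge\alpha/(2\sqrt R)=2R\lambda$. For $i=\pi_{ev}(j)$, the left side of \eqref{cons} then has norm at least $R\lambda$. Hence some $j'\in L_{v'}$ has $\pi_{ev'}(j')=i$. Labeling each vertex by a random member of its list therefore satisfies, in expectation, at least a fraction $\alpha^2/256$ of the edges.
\end{proof}

\begin{proof}[Proof of Theorem \ref{matrix}]
We may discard from $\cM$ all matrices of dimension greater than $d$. Let $\gw(M)$ be the width of the set of columns of $M$, after subtracting from each column its mean. Put $w^*=\sup_{M\in\cM}\gw(M)$. By Lemma \ref{chain} this is finite. It is positive because a non-additive matrix has distinct centered columns.

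\medskip\noindent\textbf{The constants.}
Choose $0<\alpha<1$ with $3C\sqrt\alpha<w^*/2$, and take $\eta_0$ from Lemma \ref{subspace}. Put $\ell=\lceil12C/(\alpha\eta_0)\rceil$, and choose a rational $\epsilon>0$ with
\[
10\epsilon\le\min\{\alpha\eta_0/(6\ell),\ w^*/2\}.
\]
Choose $0<r<1$ with $3C\sqrt r\le\epsilon$, and put $L=\lceil C_dr^{-2d}\rceil$. Choose $s\ge L$ so that, in any $\pm1$ matrix with at most $L$ columns, passing to $s$ random rows changes $\gw$ by at most $\epsilon$ with probability at least $1/2$. This is possible by the concentration of the Gram matrix. Choose $\nu$ with $\nu(L/r)^L<1/2$.

Fix $M_0\in\cM$ with $\gw(M_0)\ge w^*-\epsilon$, and let $q$ be its number of rows. Finally, let $k\ge8d$ be large enough for Lemma \ref{moments} to apply, with this $\epsilon$, both to $L$ vectors and to the columns of $M_0$.

\medskip\noindent\textbf{The reduction.}
Take an instance of Lemma \ref{subspace}. Put $\Omega=\Omega_0\times[k^2|\Omega_0|]$ and $N=|\Omega|$, which is a perfect square. Use the orthonormal basis $\{\sqrt N\,1_\omega\}$ of $L^2(\Omega)$. In it, a unit vector of $H$ has coordinates of size at most $\sqrt{|\Omega_0|/N}\le1/k$.

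Construct in polynomial time a family $(\xi_y)_{y\in Y}$ such that $\xi_y$ is $k$-wise independent in this basis for uniform $y$ \cite{ABI}. Let column $y$ of $W$ be $\Pi\xi_y$. Its entries are rational and at most $\sqrt N\|\xi_y\|=N$ in absolute value. For any $M$, the number $\val(M)$ is the average of $\ip{\xi_y}{\Pi M_{y,j}}$ over its columns $M_{y,j}$.

\medskip\noindent\textbf{YES instances.}
Let row $\omega$ be row $\kappa(\omega)$ of $M_0$, and for each $y$ select the best column of $M_0$. The projection $\Pi$ simply centers these columns. By Lemma \ref{moments}, $\val(M)\ge\gw(M_0)-\epsilon\ge w^*-2\epsilon$.

\medskip\noindent\textbf{NO instances.}
Let $M$ be as in the theorem. Partition its columns into at most $L$ classes of diameter at most $r$. Call a class \emph{large} if it contains at least an $r/L$ fraction of the columns. Choose a random column from each large class, and choose $s$ random rows. The resulting submatrix lies outside $\cM$ with probability at most $\nu(L/r)^L<1/2$. By the choice of $s$, we can fix the columns so that their centered versions form a set $S$ with
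\begin{equation}\label{upper}
\gw(S)\le w^*+\epsilon .
\end{equation}

Apply Lemma \ref{chain} to the projections of all columns of $M$. For a column in a large class, $\ip{\xi_y}{\Pi M_{y,j}}$ exceeds $\max_{v\in S}\ip{\xi_y}{\Pi v}$ by at most $I_r$. For the other columns, which form at most an $r$ fraction, the excess is at most $I_2$. By Cauchy--Schwarz and Lemma \ref{moments},
\begin{equation}\label{valM}
\val(M)\le\gw(\Pi S)+\epsilon+3C\sqrt r\le\gw(\Pi S)+2\epsilon .
\end{equation}

We show that $\gw(\Pi S)\le w^*-9\epsilon$. We may assume that $\gw(\Pi S)\ge w^*/2$. In the notation of Lemma \ref{gain}, we then have $\|\Pi(v(g)-v(g'))\|\ge\alpha$ with probability at least $\alpha$. Indeed, otherwise some fixed $v'\in S$ satisfies $\|\Pi(v(g)-v')\|<\alpha$ except with probability at most $\alpha$. Lemma \ref{chain} for $\Pi S$ would then give
\[
\gw(\Pi S)=\E\ip g{\Pi(v(g)-v')}\le\E I_\alpha+\sqrt\alpha\,(\E I_2^2)^{1/2}\le3C\sqrt\alpha<w^*/2 .
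\]
A difference of two members of $S$ has the form $u-\E u$, where $u$ takes values in $\{0,\pm2\}$. So the NO condition of Lemma \ref{subspace} gives $\Delta\ge\alpha\eta_0$. By Lemma \ref{gain},
\[
\gw(S)-\gw(\Pi S)\ge\frac{\alpha\eta_0}{3\ell}-\frac{2C}{\ell^2}\ge\frac{\alpha\eta_0}{6\ell}\ge10\epsilon .
\]
Together with \eqref{upper}, this proves the desired bound. Now \eqref{valM} gives $\val(M)\le w^*-7\epsilon$. Take $\eta=\epsilon$ and any rational $\theta$ between $w^*-6\epsilon$ and $w^*-3\epsilon$.
\end{proof}

\section{Proof of Lemma \ref{anchor}}\label{Sanchor}

For part (i), edit $G$ so that it conforms to $\tau$, with $A_u$ mapped to $u$. No edits are needed among the anchors. Suppose $\varphi(v)=z$ has the optimal kind $(\rho,D)$. No edits are needed between $v$ and $A_u$ for $u\in D$. For $u\notin D$ we have $h_\rho(u)=0$ by rigidity, and $\tau(z,u)\neq0$ by optimality. By (P1), half of these pairs must be edited, up to a total error of $O(n^{3/2})$. Their number is thus $K+O(n^{3/2})$, which proves (i).

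We turn to (ii), and assume $s\ge2$. Note that the total number of edits is $O(xn)=o(n^2)$.

\begin{claim}\label{extend}
Let $B$ be the witness of a fixed infeasible partial type extending $\Gamma$. Suppose that the part of $B$ on the new vertices occurs in $G'$ on a set $T$. Then for some $u\in\Gamma$ and some vertex of $B$ in the class of $u$, only $o(n)$ vertices of $A_u$ have in $G'$ the signs to $T$ that $B$ requires of that vertex.
\end{claim}

\begin{proof}
Otherwise each of the remaining vertices of $B$, say $m$ in number, has $\Omega(n)$ candidates in its anchor. Choose candidates $y_1,\dots,y_m$ independently at random. Pairs corresponding to black or white entries of $\Gamma$ have the required signs in $G$. For the gray entries, expand the product of the factors $(1\pm\chi(y_i-y_j))/2$. Each nonconstant term has expectation $o(1)$, by (P1) applied to one of its pairs with the other variables fixed. So all signs in $G$ are as required with probability at least $2^{-m^2}-o(1)$. With probability $1-o(1)$ the chosen vertices are distinct, lie outside $T$, and span no edited pair. Hence $B$ occurs in $G'$, a contradiction.
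\end{proof}

Consider the partial types obtained from $\Gamma$ by adding at most $s$ new vertices, each of which is either as in a standard extension or a clone. There are finitely many. Let $t$ bound the sizes of the witnesses of the infeasible ones. Put $a=\sum_ua_u$, and fix $\beta>0$ with $t(a+1)\beta<2^{-t-2}$.

For $v\in X_\rho$, let $e_u(v)$ be the fraction of pairs between $v$ and $A_u$ that are edited. Assign to $v$ the kind $(\rho,D(v))$, where
\[
D(v)=\{u\in\Gamma:e_u(v)\le c_\rho(u)-\beta\}.
\]

\begin{claim}\label{kinds}
Only $O(1)$ vertices of $X$ have infeasible kinds.
\end{claim}

\begin{proof}
Fix an infeasible kind $(\rho,D)$, and let $u\in D$. The \emph{trace} of a vertex of $A_u$ on a set $T\subset X$ is its vector of signs to $T$ in $G'$. Call $T$ \emph{$u$-full} if each sign vector allowed by $h_\rho(u)$ is the trace of $\Omega(n)$ vertices of $A_u$. Here all vectors are allowed if $h_\rho(u)=0$, and only the corresponding constant vector is allowed otherwise. Subsets of $u$-full sets are $u$-full.

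We show that for each $t'$ there is $L$ such that any set $T$ of $L$ vertices of kind $(\rho,D)$ has a $u$-full subset of size $t'$. This suffices. Indeed, if there were many vertices of this kind, applying the statement for each $u\in D$ in turn would give a large set that is $u$-full for all $u\in D$. This contradicts Claim \ref{extend}, applied to $\Gamma$ with one new vertex of kind $(\rho,D)$ and all other new entries unspecified.

If $h_\rho(u)\ne0$, at least a $\beta/2$ fraction of $A_u$ has at least $\beta L/2$ unedited pairs to $T$. The statement follows by the pigeonhole principle.

If $h_\rho(u)=0$, Markov's inequality shows that at least a $\beta$ fraction of $A_u$ has at most $(1-\beta)L/2$ edited pairs to $T$. By (P2) and Hoeffding's inequality, the vertices of this sort having any one trace form at most a $2e^{-\beta^2L/2}$ fraction of $A_u$. Traces of frequency less than $\beta2^{-L-1}$ account for less than a $\beta/2$ fraction. So at least $(\beta/4)e^{\beta^2L/2}$ traces have frequency at least $\beta2^{-L-1}$. For large $L$, (V1) shows that these traces exhibit all sign vectors on some $t'$ vertices of $T$.
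\end{proof}

Call $v\in X_\rho$ \emph{good} if its kind is feasible and $\sum_ua_ue_u(v)\le m_\rho+\beta$. For such $v$,
\[
\text{price}(\rho,D(v))+\sum_{u\in D(v)}a_ue_u(v)\le m_\rho+(a+1)\beta .
\]
Prices are multiples of $1/2$. Hence the kind of $v$ is optimal, and $e_u(v)\le(a+1)\beta$ for all $u\in D(v)$. Call an anchor vertex \emph{good} if it lies in at most $\beta n$ edited pairs among the anchors. Let $Z$ and $Z'$ be the sets of vertices of $X$ and of the anchors, respectively, that are not good.

\begin{claim}\label{good}
Take an infeasible partial type from the finite list above. The part of its witness on the new vertices does not occur in $G'$ with each class placed on good vertices of the prescribed kind, or, for a clone of $u$, on good vertices of $A_u$.
\end{claim}

\begin{proof}
Suppose it occurs on $T$. Consider a vertex of the witness in the class of $u\in\Gamma$. By (P2), at least a $2^{-t}-o(1)$ fraction of $A_u$ has in $G$ the signs to $T$ required of that vertex. Each member of $T$ to which a sign is required has at most $(a+1)\beta|A_u|$ edited pairs to $A_u$. So at least a $2^{-t-1}$ fraction has the required signs in $G'$. This contradicts Claim \ref{extend}.
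\end{proof}

This gives the assertion about witnesses in (ii). It remains to count the edits. Let $(\rho,D)$ be optimal and $u\notin D$. By rigidity, the partial type with a vertex of this kind joined in gray to a clone of $u$, with the other new entries unspecified, is infeasible. By Claim \ref{good} and (V3), the sign matrix of $G'$ between the good vertices of kind $(\rho,D)$ and $A_u\setminus Z'$ has dimension bounded in terms of the frame alone. By (P1) and Lemma \ref{disc}, half of these pairs are edited, up to an error of $O(n^{2-c})$, where $c$ depends only on the frame.

Thus the good vertices of $X$ lie in at least $\sum_\rho m_\rho n|X_\rho\setminus Z|-x|Z'|/2-O(n^{2-c})$ edited pairs to the anchors. By Claim \ref{kinds}, all but $O(1)$ vertices of $X_\rho\cap Z$ lie in at least $(m_\rho+\beta)n$ such pairs each. Among the anchors there are at least $\beta n|Z'|/2\ge x|Z'|/2$ edits. Altogether, the number of edits not inside $X$ is at least
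\[
K+\beta n|Z|-O(n^{2-c}).
\]
As this is at most $K+x^2$, the bound on $|Z|$ follows as well. \qed

\section{Proof of Lemma \ref{frames}}\label{Sframes}

Unless stated otherwise, all weights are 1 and $h_1=h_2=h$. Observe that if the kinds $(\rho,\Gamma)$ are feasible, then they are the only optimal ones, and the frame is automatically rigid.

Let $k$ be the largest number of mutually gray vertices in an admissible type. By Ramsey's theorem $k\ge1$. Since some graph violates $\cP$, the number $k$ is finite.

\medskip\noindent\textbf{Case 1.} \emph{Some admissible type has a set $\Gamma$ of $k-1$ mutually gray vertices, and a mixed pair both of whose vertices are gray to all of $\Gamma$.}

Use this $\Gamma$ with $h=0$. The kind $\Gamma$ is feasible. The frame is tight by the maximality of $k$, and the mixed pair makes it rich.

If $k=1$ we are in this case. Indeed, not all split graphs then satisfy $\cP$. As $\cP$ is not degenerate, it holds for all members of one of the families $K_{t,t}$, $2K_t$, $Q_t$, $\overline Q_t$. The corresponding two-vertex type is admissible and mixed. From now on assume that Case 1 fails, so $k\ge2$.

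\medskip\noindent\textbf{Case 2.} \emph{Some admissible type $\Gamma$ consists of $k$ mutually gray vertices, two of which, $u_1$ and $u_2$, have the same color.}

We may assume that they are white. Take $h=0$, with weight 1 on $u_1,u_2$ and weight 2 elsewhere. The kind $\Gamma$ is infeasible. The kind $D_i=\Gamma\setminus\{u_i\}$ is realized by a twin of $u_i$. So $D_1,D_2$ are the optimal kinds, and the two twins are white and joined in gray.

A vertex of kind $D_i$ that is gray to a clone of $u_i$ would give $k+1$ mutually gray vertices. Hence the frame is rigid. If $z,z'$ have kind $D_i$, then neither $z,u_i$ nor $z,z'$ is mixed, as Case 1 fails. So $zz'$ is white, and (b) holds.

\medskip
Assume now that both cases fail. Then $k=2$, and every admissible type has the following properties.
\begin{enumerate}
\item[(F1)] Each gray pair has one black and one white end.
\item[(F2)] Two gray neighbors of the same vertex do not form a mixed pair.
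\end{enumerate}
In particular, all split graphs satisfy $\cP$. Call a vertex \emph{loose} if it has a gray neighbor. Below, $b,b_i$ denote black vertices and $w,w_i$ white ones.

\medskip\noindent\textbf{Case 3.} \emph{Some admissible type $\tau$ has loose vertices $b_1,b_2$ joined in white.}

Let $w_i$ be a gray neighbor of $b_i$. By (F2), $w_1\ne w_2$, and neither $b_1w_2$ nor $b_2w_1$ is gray. Restrict $\tau$ to these four vertices.

Suppose first that some admissible type containing $\tau$ has a vertex $z$ that is gray to both $w_1$ and $w_2$. By (F2), $z$ is black and is joined in black to $b_1$ and $b_2$. Take $\Gamma=\{w_1,w_2\}$ and
\[
(h_1(w_1),h_1(w_2))=(0,\tau(b_1,w_2)),\qquad(h_2(w_1),h_2(w_2))=(\tau(b_2,w_1),0).
\]
Then $b_\rho$ has kind $(\rho,\Gamma)$. All vertices of these kinds are black by (F1), so the frame is tight. Add twins $z_1,z_2$ of $z$, and recolor one gray pair at each so that $z_\rho$ has kind $(\rho,\Gamma)$. The matrix with rows $b_1,z_1$ and columns $b_2,z_2$ has exactly one entry $-1$. So the frame is rich.

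Suppose next that there is no such $z$. Take $\Gamma=\tau$ and $h=0$, with weight 2 on $w_1,w_2$ and weight 1 on $b_1,b_2$. By (F2) and our assumption, every feasible kind has at most one element. Twins of $b_1,b_2$ show that the optimal kinds are $\{w_1\}$ and $\{w_2\}$. Vertices of these kinds are black, so the frame is tight, and the two twins make it rich.

For rigidity, let $z$ have kind $\{w_1\}$; the other kind is symmetric. A clone of $b_i$ is gray to $w_i$, so it is black and cannot be gray to $z$. A clone $w_2'$ of $w_2$ is gray to $b_2$, so it is white, and $\{b_1,b_2,w_1,w_2'\}$ is a copy of $\tau$. By our assumption, $z$ is not gray to $w_2'$.

\medskip
Assume from now on that Case 3 fails for both $\cP$ and its complement.

\medskip\noindent\textbf{Case 4.} \emph{Some admissible type has a gray pair $bw$, and a mixed pair both of whose vertices are joined in white to $b$.}

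Take $\Gamma=\{b,w\}$, with $h(b)=-1$ and $h(w)=0$. As Case 3 fails, a vertex joined in white to $b$ cannot be both loose and black. In particular it cannot be gray to $w$. Nor can it be gray to a clone of $w$, since such a clone is white by (F1). Hence $\{b\}$, of price $1/2$, is the only optimal kind, and the frame is rigid. Every gray pair has a loose black end, so the frame is tight. The mixed pair makes it rich.

\medskip
Assume that Case 4 also fails for both $\cP$ and its complement. Then no admissible type has a loose vertex $b$ joined in white to a black vertex $z$. For otherwise, take a twin $w'$ of a gray neighbor of $b$ and recolor $w'b$ white; the mixed pair $z,w'$ puts us in Case 4.

Since $\cP$ is not degenerate, we may assume, after complementing if necessary, that every $2K_t$ satisfies it. So the type formed by $b_1,b_2$ joined in white is admissible. Two cases remain.

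\medskip\noindent\textbf{Case 5.} \emph{Some admissible type contains such $b_1,b_2$ and a gray pair $bw$.}

By the preceding observation, $b_1$ and $b_2$ are not loose. If both were joined in black to $w$, then Case 4 would hold for the complement. So we may assume that $wb_2$ is white. Take $\Gamma=\{b_2\}$ and $h(b_2)=-1$. The kind $\Gamma$ is feasible. By the same observation the frame is tight. The mixed pair $b_1,w$ makes it rich.

\medskip\noindent\textbf{Case 6.} \emph{No admissible type contains both such $b_1,b_2$ and a gray pair.}

Take $\Gamma=\{b_1,b_2\}$ and $h=0$. Admissible extensions have no gray pairs. So the only feasible kind is $\emptyset$, and the frame is rigid and tight. Twins of $b_1,b_2$ make it rich. \qed

\section{Proof of Theorem \ref{main}}\label{Smain}

\subsection{Degenerate properties}

An error of $O(n^{2-\delta})$ suffices, since we may decrease $\delta$ and store the answers for small graphs.

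Suppose first that all split graphs satisfy $\cP$. Chudnovsky and Seymour \cite{CS} proved that for each $t$ there is $k$ with the following property. The vertex set of any graph with no induced $K_{t,t}$ and no induced $2K_t$ is the union of a set with clique number at most $k$ and a set with independence number at most $k$.

By Ramsey's theorem, the first set contains no $K_{s,s}$ as a subgraph, for some $s=s(k,t)$. So it spans $O(n^{2-1/s})$ edges \cite{KST}. Likewise, the second set spans $O(n^{2-1/s})$ non-edges. Hence $E'_\cP(G)$ is within $O(n^{2-1/s})$ of the distance from $G$ to being split, which is computable in polynomial time \cite{HS}.

Otherwise all of $K_{t,t},2K_t,Q_t,\overline Q_t$ violate $\cP$. Fox and Sudakov \cite{FS} proved that if $n\ge(16/\epsilon)^{2t+1}$, then every $n$-vertex graph with at least $\epsilon\binom n2$ edges and at least $\epsilon\binom n2$ non-edges has one of these four as an induced subgraph. So every graph satisfying $\cP$ is within $O(n^{2-1/(2t+1)})$ edits of being empty or complete. By Tur\'an's theorem, the first alternative occurs for large $n$ only if all empty graphs satisfy $\cP$, and the second only if all complete graphs do. It thus suffices to output the distance from $G$ to the nearest empty or complete graph satisfying $\cP$.

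\subsection{Non-degenerate properties}

Fix $\delta>0$ and a frame given by Lemma \ref{frames}. Below, $0<c\le1/5$ is a sufficiently small constant depending only on $\cP$, and $\gamma$ is a rational with $0<\gamma\le\min(c,\delta)/4$. For an instance of size $m$ we take $n=m^{\lceil4/\gamma\rceil}$ and $x=\Theta(n^{1-\gamma})$. The host graph has $O(n)$ vertices and is built in polynomial time. The permitted approximation error, the terms $n^{2-c}$, and the quantity $x|Z|$ from Lemma \ref{anchor} are all
\begin{equation}\label{error}
O(n^{2-3\gamma})=o(x^2/m^2).
\end{equation}
In proving lower bounds we may assume that $E'_\cP(G)\le K+x^2$. We then let $G'$ be a nearest graph satisfying $\cP$ and apply Lemma \ref{anchor}(ii).

\medskip\noindent\textbf{Case (b).}
Let $F$ be a graph on $m$ vertices, and let $\ell$ be the least number of edges whose deletion makes it bipartite. Let $G[X]$ be the $b$-blowup of $F$, with $X=X_1$ and $x=mb$. Mapping the two sides of an optimal cut to the two white vertices in (b), Lemma \ref{anchor}(i) gives $E'_\cP(G)\le K+b^2\ell+O(n^{2-c})$.

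Conversely, a standard extension with two new vertices of kind $D_i$ joined in black, with their own colors unspecified, is infeasible. So for some fixed $t$, the vertices of kind $D_i$ span no $K_{t,t}$ in $G'$, induced or not. They therefore span $O(x^{2-1/t})$ edges of $G'$ \cite{KST}. On the other hand, every bipartition of $X$ has at least $b^2\ell$ edges of $G$ inside its parts, as one sees by choosing a random vertex from each blown-up class. Hence at least $b^2\ell-x|Z|-O(x^{2-1/t})$ edits lie inside $X$.

Taking $c\le1/t$, we get $E'_\cP(G)=K+b^2\ell+o(b^2)$ from \eqref{error}. An approximation of $E'_\cP(G)$ thus determines $\ell$, and solves MAX-CUT.

\medskip\noindent\textbf{Case (a).}
Let $\cM$ consist of all matrices $(\tau(z_i,z_j'))$, where $\tau$ is an admissible extension, and the $z_i$ and $z_j'$ are new vertices of optimal kinds of sorts 1 and 2, respectively. By tightness these are $\pm1$ matrices. Adding twins shows that $\cM$ is closed under repeating rows and columns. By richness it contains a non-additive matrix.

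By tightness, a standard extension with two new vertices joined in gray is infeasible. So Lemma \ref{anchor}(ii), (V3) and (V1) show that the sign matrix of $G'[X\setminus Z]$ has dimension at most some $d$ depending only on the frame. Apply Theorem \ref{matrix} to $\cM$ and $d$, obtaining $M_0,s,\nu,\eta,\theta$. We use Lemma \ref{anchor} with $2s$ in place of $s$.

Given $W$ on $\Omega\times Y$, put $N=|\Omega|$ and $m=N|Y|$. Let $X_1=\Omega\times[b|Y|]$ and $X_2=Y\times[bN]$, so that both have size $x/2=mb$. Define a symmetric function $f$ on $X\times X$ by $f((\omega,i),(y,j))=W(\omega,y)/N$, with $f=0$ inside $X_1$ and inside $X_2$. Recall that $X\subset\mathbb F_p$. Join $u,v\in X$ if the least nonnegative residue of their product modulo $p$ is less than $(1+f(u,v))p/2$.

The Fourier coefficients of an interval of $\mathbb F_p$ have absolute sum $O(\log p)$. For $j\ne0$, the matrix $(e^{2\pi ijuv/p})_{u,v}$ has norm $\sqrt p$. Also, $f$ is constant on each of $O(m)$ blocks. Hence the sign matrix of $G[X]$ minus $f$ has all its submatrix sums $O(mn^{3/2}\log n)=O(n^{1.6})$.

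Let $G''$ be a graph on $X$ whose sign matrix has bounded dimension, and let $M$ be the $X_1\times X_2$ block of that matrix. A pair with signs $g$ and $g''$ in the two graphs costs $(1-gg'')/2$ edits. So by Lemma \ref{disc}, the number of pairs on which $G''$ differs from $G[X]$ is
\begin{equation}\label{cost}
\frac12\binom x2-\frac{x^2}{8N}\val(M)+O(n^{2-c}).
\end{equation}
Put $T=K+\frac12\binom x2-\theta x^2/(8N)$.

In a YES instance, fix an admissible extension realizing $M_0$, and map $X_1$ and $X_2$ to its new vertices according to the selected rows and columns. Lemma \ref{anchor}(i) and \eqref{cost} give
\[
E'_\cP(G)\le T-\frac{\eta x^2}{8N}+O(n^{2-c}).
\]

In a NO instance, obtain $G''$ from $G'[X]$ by making each vertex of $X_\rho\cap Z$ an adjacent twin of a fixed vertex of $X_\rho\setminus Z$. This changes at most $x|Z|$ pairs. It only repeats rows and columns of the sign matrix of $G'[X\setminus Z]$, so the dimension is at most $d$.

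We claim that, for large $n$, a random $s\times s$ submatrix of $M$ lies outside $\cM$ with probability at most $\nu$. Suppose not. Since $|Z|=o(x)$, there are then a matrix $M^*\notin\cM$ and a list of $2s$ kinds such that $\Omega(x^{2s})$ tuples of distinct vertices of $X\setminus Z$ have these kinds and give the submatrix $M^*$. By a theorem of Erd\H{o}s \cite{Er}, a $2s$-partite $2s$-uniform hypergraph of positive density contains complete $2s$-partite subgraphs of any fixed size. So there are $2s$ disjoint sets, of any fixed size we wish, all of whose transversals are such tuples.

Consider the standard extension with $2s$ new vertices of these kinds, with the entries of $M^*$ between the two sorts, and with $*$ elsewhere among the new vertices. It is infeasible, because $M^*\notin\cM$. It has no gray pair of new vertices, so the new part of its witness occurs in the sets just found. This contradicts Lemma \ref{anchor}(ii) and proves the claim.

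Thus $\val(M)\le\theta-\eta$. By Lemma \ref{anchor}(ii) and \eqref{cost},
\[
E'_\cP(G)\ge T+\frac{\eta x^2}{8N}-x|Z|-O(n^{2-c}).
\]
Since $N\le m$, estimate \eqref{error} shows that comparing an approximation of $E'_\cP(G)$ with $T$ distinguishes the two cases for all large instances. This completes the proof. \qed

\section{Concluding Remarks and Open Problems}\label{open}

\begin{itemize}
\item The error term in the second part of Theorem \ref{main} is unlikely to be improvable in this generality. The distance to bipartiteness can be approximated within $\epsilon n^2$ in randomized time $2^{\mathrm{poly}(1/\epsilon)}n^{O(1)}$ \cite{ADKK}. So $NP$-hardness with error $n^{2-o(1)}$ would give subexponential randomized algorithms for all of $NP$. Individual properties may be harder.

\item The reduction uses only finitely many constants that depend on $\cP$, which is why no decidability assumption is needed. We have not tried to make these constants effective.

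\item For degenerate properties we do not determine the best achievable exponent. This includes the problem on sparse monotone properties raised in \cite{ASS}.

\item Our proof uses both additions and deletions. For hereditary properties, allowing only deletions gives a different problem, which is $NP$-hard already for split graphs \cite{NSS}. It would be interesting to know which additive approximations are possible there.
\end{itemize}

\end{document}
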